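\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Ql}{\bar{\mathbf{Q}}_\ell}
\newcommand{\GL}{\operatorname{\mathbf{GL}}}
\newcommand{\SL}{\operatorname{\mathbf{SL}}}
\newcommand{\Sp}{\operatorname{\mathbf{Sp}}}
\newcommand{\SO}{\operatorname{\mathbf{SO}}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\der}{{\operatorname{der}}}
\newcommand{\half}{\tfrac12}

\newtheorem{Thm}{Theorem}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{Rque}[Thm]{Remarks}
\numberwithin{equation}{section}

\begin{document}

\title[The Tate conjecture for products]{The Tate conjecture for products of abelian varieties of dimension at most three}
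\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Tate conjecture, over every finitely generated field, for arbitrary products of abelian varieties of dimension $\le 3$, of abelian varieties of CM type and of some others. In particular it holds for all products of curves of genus $\le 3$. We also reduce the Tate conjecture for abelian fivefolds to the case of fourfolds.
\end{abstract}

\maketitle

\section*{Introduction}

Let $k$ be a finitely generated field, $\bar k$ an algebraic closure and $\ell$ a prime different from the characteristic. If $X$ is smooth and projective over $k$, a \emph{Tate class} on $X$ is an element of $H^{2n}(X_{\bar k},\Q_\ell(n))$ fixed by an open subgroup of the Galois group. We say that \emph{the Tate conjecture holds for $X$} if every Tate class is a linear combination of classes of cycles on $X_{\bar k}$. By averaging, this is the usual conjecture over all finite extensions of $k$.

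Kahn \cite[Th.~1]{kahn} proved this conjecture, along with the Hodge, Ogus and de Rham--Betti conjectures, for products of elliptic curves. He showed moreover that the classes in question are generated in degree $2$. For other abelian varieties, the closest results that we know of are the following.
\begin{itemize}
\item In characteristic $0$, the Mumford--Tate conjecture is stable under products (Commelin \cite{commelin}, after Lombardo \cite{lombardo}). The Hodge conjecture holds in dimension $4$ (Markman \cite{markman}) and in the CM case \cite{cm}. See \cite{weil} for powers of varieties with an imaginary quadratic action.
\item Over finite fields, the Tate conjecture was proven in dimension $4$ by Broe \cite{broe} and in dimension $5$ by Li \cite{li}. It now holds in all dimensions, by \cite{cm} and a theorem of Milne \cite{milne2}.
\item Beyond finite fields, the case of fourfolds is the subject of the work of Broe and Jiang \cite{bj}.
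\end{itemize}

Here we extend Kahn's theorem on the Tate conjecture to factors of higher dimension, with no bound on their number and no condition on $k$ or $\ell$.

Let $A$ be a simple abelian variety over $\bar k$. Let $e$ be the degree of the centre of $\End^0(A)$, write $\dim_\Q\End^0(A)=ed^2$, and put
\[r(A)=2\dim A/ed.\]
Thus $r(A)=1$ if and only if $A$ is of CM type. Types I to IV refer to Albert's classification.

\begin{Thm}\label{t0}
Let $X$ be an abelian variety over a finitely generated field $k$. Suppose that each simple factor $A$ of $X_{\bar k}$ satisfies one of the following conditions:
\begin{itemize}
\item[(a)] $\dim A\le 3$;
\item[(b)] $A$ is of CM type;
\item[(c)] $A$ is of type I or II, and either $r(A)=2$, or $\dim A=5$, or $\dim A=4$ and $\End(A)\ne\Z$.
\end{itemize}
Then the Tate conjecture holds for $X$. If all the simple factors which are of CM type or of type IV are elliptic curves, the algebra of Tate classes on $X$ is generated in degree $2$.
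\end{Thm}

\begin{Cor}\label{c0}
a) The Tate conjecture holds for any product of smooth projective curves over $k$, each of which has genus $\le 3$ or a Jacobian of CM type.\\
b) The Hodge conjecture holds for any complex abelian variety whose simple factors satisfy (a), (b) or (c).
\end{Cor}

The same method gives:

\begin{Thm}\label{t5}
Let $X$ be an abelian variety of dimension $5$ over $k$. If $X_{\bar k}$ has no simple factor of dimension $4$, the Tate conjecture holds for $X$. If it has such a factor $Y$, the conjecture for $Y$ implies the conjecture for $X$.
\end{Thm}

\begin{Rque}
a) The essential new case is that of infinite fields of characteristic $p>0$, where there is no Mumford--Tate group to start from. In characteristic $0$, these statements can also be approached by combining known cases of the Mumford--Tate conjecture with \cite{commelin,markman,cm}.\\
b) The proof of the first assertion of Theorem \ref{t0} uses the recent preprints \cite{markman} and \cite{cm}, through Theorems \ref{markman} and \ref{cm} below. The proof of the second one uses neither.\\
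c) We do not reach all abelian varieties, nor all products of fourfolds. Proposition \ref{simple} is false in dimension $4$ by Mumford's examples \cite{mumford}. Nothing is claimed here about the Ogus and de Rham--Betti conjectures, for which see \cite{tang,ksv}.
\end{Rque}

\subsection*{Some words on the proof}
There are three steps.

A) We compute the derived group of the $\ell$-adic monodromy group (Theorem \ref{product}). As in \cite{kahn}, the inputs are the conjecture for divisors and Goursat's lemma. They no longer suffice: $\Sp_4$, $\Sp_6$ and $\SL_3$ have proper irreducible subgroups, and two representations might differ by a character. We exclude these possibilities by looking at the slopes of one sufficiently general Frobenius element. This is an elementary form of Serre's method of Frobenius tori \cite{serre-ribet}; see also \cite{pink}. It works in the same way in all characteristics.

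B) A threefold $A$ with multiplication by an imaginary quadratic field contributes a determinant among the invariants. Over $\C$ this is accounted for by Weil classes on the product of $A$ with a CM elliptic curve, as in Moonen--Zarhin \cite{mz}. We carry Markman's cycles to characteristic $p$ by lifting $A$ up to isogeny (Proposition \ref{weil}). Markman's theorem was already applied in characteristic $p$ in \cite{broe,li}.

C) Classical invariant theory and these cycles transfer any Tate class to an abelian variety of CM type.

\subsection*{Notation}
We write $H^*(X)=H^*(X_{\bar k},\Ql)$, and $\bar\Q$ for the field of algebraic numbers in $\Ql$. A class is \emph{algebraic} if it is a $\Ql$-linear combination of cycle classes. This extension of coefficients does not affect our statements; neither does an isogeny or a finite extension of $k$. We omit Tate twists when speaking of algebraic classes.

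\section{Review of the results used}

\begin{thm}[Tate, Zarhin, Mori, Faltings; see {\cite[Ch.~XII]{mb}, \cite[Ch.~VI]{fw}}]\label{faltings}
Let $X$ be an abelian variety over a finitely generated field. The Galois representation $H^1(X)$ is semi-simple, and its commutant is given by $\End(X)\otimes\Ql$. The Tate classes in $H^2(X)$ are algebraic.
\end{thm}

\begin{thm}[{\cite[Cor.~1.6.1]{markman}}]\label{markman}
The Hodge conjecture holds for complex abelian varieties of dimension $4$.
\end{thm}

\begin{thm}[{\cite{cm,milne2}; see \cite[Th.~2.1 and 3.1]{milne3}}]\label{cm}
The Hodge conjecture holds for complex abelian varieties of CM type. The Tate conjecture holds for abelian varieties over finite fields.
\end{thm}

\begin{cor}\label{ccm}
The Tate conjecture holds for any abelian variety $B$ of CM type over a finitely generated field $k$.
\end{cor}

\begin{proof}
Up to isogeny and a finite extension of $k$, $B$ comes from a finite extension $k_0\subseteq k$ of the prime field \cite{oort1}. The absolute Galois group of $k$ has open image in that of $k_0$, so we may assume $k=k_0$. If $k_0$ is a number field, the Tate classes on $B$ are spanned by Hodge classes \cite{pohlmann}. In both cases, Theorem \ref{cm} concludes.
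\end{proof}

\section{Background}\label{s2}

Let $X\ne0$ be an abelian variety over $k$, and let $G$ be the Zariski closure of the image of the Galois group in $\GL(H^1(X))$. We take $k$ \emph{large}: $G$ is connected, and the simple factors of $X_{\bar k}$ and all endomorphisms are defined over $k$. By Theorem \ref{faltings}, $G$ is reductive. Let $\nu$ be its character on $\Ql(-1)\subseteq H^2(X)$. The Tate classes of degree $2n$ are the vectors on which $G$ acts by $\nu^n$.

Let $A$ be a simple factor of $X$, and let $F$ be the centre of $\End^0(A)$. Then
\[H^1(A)\simeq\bigoplus_{\sigma:F\to\bar\Q}V_\sigma^{\oplus d},\qquad \dim V_\sigma=r(A).\]
We call the $V_\sigma$ the \emph{constituents} of $A$. By Theorem \ref{faltings} they are irreducible, and they are pairwise non-isomorphic as $\sigma$ and the isogeny class of $A$ vary. They remain irreducible under $G^\der$. A polarisation gives
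\begin{equation}\label{dual}
V_{\bar\sigma}\simeq V_\sigma^\vee\otimes\nu ,
\end{equation}
where $\bar\sigma$ is the complex conjugate of $\sigma$. In type IV we have $\bar\sigma\ne\sigma$. Otherwise $\bar\sigma=\sigma$, and \eqref{dual} is a bilinear form on $V_\sigma$, alternating in types I and II and symmetric in type III \cite[\S2]{milne1}.

We shall need the irreducible connected semi-simple subgroups of $\GL_r$ for a few small $r$. They are read off from Weyl's dimension formula. Write $S_r$ for the image of $\SL_2$ in its irreducible representation of dimension $r$; thus $S_3=\SO_3$.
\begin{equation}\label{list}
\begin{array}{l|l}
r=2&\SL_2\\
r=3&\SL_3,\ \SO_3\\
r=4&\SL_4,\ \SO_4,\ \Sp_4,\ S_4\\
r=5&\SL_5,\ \SO_5,\ S_5\\
r=6,\text{ symplectic}&\Sp_6,\ S_6,\ \SL_2\otimes\SO_3\\
r=10,\text{ symplectic}&\Sp_{10},\ S_{10},\ \SL_2\otimes\SO_5,\ \SL_2\otimes S_5
\end{array}
\end{equation}

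\section{Slopes}\label{s3}

Fix a maximal torus $T$ of $G$. A \emph{weight} is a character of $T$ occurring in $H^1(X)$; characters are written multiplicatively. If $x$ is a weight, so is $\nu/x$.

Choose a normal integral scheme $S$ of finite type over $\Z[1/\ell]$, with function field $k$, over which $X$, its simple factors and their endomorphisms extend. A point $s$ of $S$ with values in a finite field has a geometric Frobenius in $G(\Ql)$, defined up to conjugation. Let $t_s\in T(\Ql)$ be conjugate to its semi-simple part.

\begin{lemma}\label{general}
There is a point $s$ with the following property. If $\chi\ne1$ is a character of the form $x/y$ or $x^2/yz$, where $x,y,z$ are weights, then $\chi(t_s)$ is not a root of unity.
\end{lemma}

\begin{proof}
The numbers $x(t_s)$ are the roots of a polynomial of degree $2\dim X$ over $\Q$. Hence there is an integer $N>0$, independent of $s$, such that $\chi(t_s)^N=1$ whenever $\chi(t_s)$ is a root of unity. The union of the kernels of the finitely many characters $\chi^N$ is a proper closed subset of $T$. So is its image in the quotient of $T$ by the Weyl group, and so is the inverse image of the latter in $G$. By Chebotarev's theorem \cite[Th.~7]{serre}, the Frobenius classes are Zariski dense in $G$.
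\end{proof}

We fix such an $s\in S(\F_q)$ from now on. In this section and in Sections \ref{s4} and \ref{s7}, $p$ is the characteristic of $\F_q$, and $v$ denotes a valuation of $\bar\Q$ above $p$ with $v(q)=1$. The \emph{slope} at $v$ of a weight $x$ is $v(x):=v(x(t_s))$. We have
\[0\le v(x)\le 1,\qquad v(\nu/x)=1-v(x).\]
We call a finite multiset of rational numbers \emph{integral} if each of its elements, multiplied by its multiplicity, is an integer.

\begin{lemma}\label{slopes}
Let $A$ be a simple factor of $X$.\\
a) If $x\ne y$ are weights, then $v(x)\ne v(y)$ for some $v$.\\
b) For every $v$, the multiset of slopes of $H^1(A)$ is integral.\\
c) Suppose that $\End^0(A)=F$ is a field. There is $P\in F[t]$ such that $\sigma(P)$ is the characteristic polynomial of $t_s$ on $V_\sigma$, for all $\sigma$.\\
d) Suppose that $\End^0(A)=K$ is imaginary quadratic and $\dim A\ge2$. Let $\Sigma_v$ be the multiset of slopes of $V_\sigma$ at $v$. Then, for every $v$:
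\begin{itemize}
\item the elements of $\Sigma_v$ are not all equal;
\item if $p$ splits in $K$, then $\Sigma_v$ is integral;
\item otherwise $\Sigma_v=1-\Sigma_v$, and the union of two copies of $\Sigma_v$ is integral.
\end{itemize}
\end{lemma}

\begin{proof}
a) The number $(x/y)(t_s)$ is a quotient of two Weil $q$-numbers. It has absolute value $1$ at all places which do not divide $p$, including the archimedean ones. It is not a root of unity, so Kronecker's theorem applies.

b) These are the slopes of the isocrystal $M$ of the fibre $A_s$, and the slopes of any isocrystal form an integral multiset (Manin; see \cite[Ch.~IV, V]{demazure}).

c) Let $\pi$ be the Frobenius endomorphism of $A_s$. For $a\in F$ and $n\ge0$ the trace of $a\pi^n$ on $H^1$ is rational. So it equals $\operatorname{Tr}_{F/\Q}(ac_n)$ for a unique $c_n\in F$ independent of $a$. The trace of $\pi^n$ on $V_\sigma$ is then $\sigma(c_n)$, and Newton's formulas give $P$.

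d) Since $G$ is connected and $V_\sigma$ is irreducible of dimension $\ge2$, it has two distinct weights. By a), the first claim holds for one $v$. By c), for $\tau\in\operatorname{Gal}(\bar\Q/\Q)$, the multiset $\Sigma_{v\circ\tau}$ consists of the slopes of $V_{\tau\sigma}$ at $v$. By \eqref{dual}, it is $\Sigma_v$ or $1-\Sigma_v$. So the first claim holds for all $v$.

If $p$ splits, $M$ is the sum of two isocrystals, on which $K$ acts through its two embeddings into $\Q_p$. The traces used in c) are the same in crystalline cohomology. Hence the characteristic polynomials of $\pi$ on these summands are the two images of $P$ in $\Q_p[t]$, and $\Sigma_v$ is the multiset of slopes of one of them.

If $p$ does not split, then $v\circ\sigma=v\circ\bar\sigma$ on $K$. So $V_\sigma$ and $V_{\bar\sigma}$ have the same slopes at $v$, and we apply \eqref{dual} and b).
\end{proof}

Let us call $A$ a \emph{unitary threefold} if $\dim A=3$ and $\End^0(A)$ is an imaginary quadratic field. In that case, Lemma \ref{slopes} d) leaves exactly five possibilities for $\Sigma_v$:
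\begin{equation}\label{five}
(0,0,1),\quad(0,1,1),\quad(0,\half,\half),\quad(\half,\half,1),\quad(0,\half,1).
\end{equation}
The last one corresponds to a non-split $p$. Observe that it is the only arithmetic progression in the list, and that no triple in the list is a translate of another.

\section{The monodromy group over a large ground field}\label{s4}

\begin{prop}\label{simple}
Let $A$ be a simple factor of $X$, not of CM type, which satisfies (a) or (c) of Theorem \ref{t0}. Let $V$ be a constituent of $A$ and $H$ the image of $G^\der$ in $\GL(V)$. Then either $A$ is of type I or II and $H=\Sp(V)$, or $A$ is a unitary threefold and $H=\SL(V)$.
\end{prop}

\begin{proof}
Put $g=\dim A$ and $r=r(A)\ge2$, so that $red=2g$.

1) \emph{Types I and II.} There is nothing to prove if $r=2$. Otherwise $(r,ed)$ is one of $(4,1)$, $(4,2)$, $(6,1)$, $(10,1)$. By \eqref{list}, we have two cases to exclude.

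Suppose that $H=S_r$. The eigenvalues of $t_s$ on $V$ form a geometric progression. If $e=2$, so do those on the other constituent, by Lemma \ref{slopes} c). The slopes of each constituent of $A$ thus form an arithmetic progression, symmetric about $\half$. Hence a slope $\ne\half$ has multiplicity at most $ed\le2$ in $H^1(A)$. By Lemma \ref{slopes} b), all slopes belong to $\{0,\half,1\}$. But by Lemma \ref{slopes} a), $V$ has $r\ge4$ distinct slopes at some $v$. This is a contradiction.

Suppose that $H=\SL_2\otimes H'$, where $H'$ is $\SO_3$, $\SO_5$ or $S_5$. Then $V=H^1(A)$. Its weights are distinct, of the form $\pi\beta$ and $\pi'\beta$, where $\pi/\pi'$ is a root of $\SL_2$ and $\beta$ runs through the $g$ weights of $H'$. The latter consist of $1$ and of $(g-1)/2$ pairs of inverse characters.

The weights $\pi$ and $\pi'$ are the only weights $x$ of $V$ such that $x^2=yz$ for $(g-1)/2$ pairs $\{y,z\}$ of distinct weights of $V$. Indeed, for $x=\pi\beta$ or $\pi'\beta$, this condition says that the set of weights of $H'$ is symmetric about $\beta$. By Lemma \ref{general}, the same property singles out $\pi(t_s)$ and $\pi'(t_s)$ among the eigenvalues of $t_s$ on $V$, which are distinct. So these two numbers are the roots of a quadratic polynomial over $\Q$. The kernel of this polynomial in the Frobenius of $A_s$ has dimension $1$. Therefore they are the Frobenius eigenvalues of an elliptic curve.

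By Lemma \ref{slopes} a), this curve is ordinary. At every $v$, one of $\pi,\pi'$ then has slope $0$. Since slopes are nonnegative, we get $v(\beta^{\pm1})\ge0$, hence $v(\beta)=0$, for all $\beta$ and all $v$. This contradicts Lemma \ref{slopes} a).

2) \emph{Type III, $g\le3$.} Here $d=2$, $e=1$ and $r=g$. We cannot have $r=2$, because $\SO_2$ is commutative. So $r=3$ and $H=\SO_3$. At a suitable $v$ the slopes of $V$ are $(\lambda,\half,1-\lambda)$ with $\lambda<\half$. Lemma \ref{slopes} b) gives $\lambda=0$, so that $A_s$ has $p$-rank $2$. The quaternion algebra $\End^0(A)$ therefore acts on a $\Q_p$-vector space of dimension $2$, and on a $\Q_{\ell'}$-vector space of dimension $6$ for every prime $\ell'\ne p$. These dimensions are not divisible by $4$, so it splits at every finite place. This is impossible for a division algebra.

3) \emph{Type IV, $g\le3$.} Here $e=2$, $d=1$ and $r=g$. Write $V=V_\sigma$.

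Suppose that $g=2$, and let $x,y$ be the weights of $V$. By Lemma \ref{slopes} d), we have $v(x)+v(y)=1$ for every $v$. So $x=\nu/y$ by Lemma \ref{slopes} a). Then $V_\sigma$ and $V_{\bar\sigma}$ have the same weights and are isomorphic, which is false.

Thus $g=3$. If $H=\SO_3$, the weights of $V$ have the form $\mu\beta^{-1},\mu,\mu\beta$. By \eqref{five}, $v(\mu)=\half$ for every $v$. So $\mu=\nu/\mu$, and again $V_\sigma\simeq V_{\bar\sigma}$. Hence $H=\SL_3$.
\end{proof}

\begin{thm}\label{product}
Let $X$ be as in Theorem \ref{t0}, and consider its simple factors not of CM type, up to isogeny. Let $V_1,\dots,V_a$ be all the constituents of those of type I or II. Choose one constituent $W_j$ of each of the remaining ones, $1\le j\le b$. Then
\[G^\der=\prod_{i=1}^a\Sp(V_i)\times\prod_{j=1}^b\SL(W_j).\]
\end{thm}

\begin{proof}
The group $G^\der$ acts trivially on the constituents of dimension $1$, so it embeds in the right hand side. By Proposition \ref{simple}, its Lie algebra maps onto each of the simple Lie algebras $\mathfrak{sp}(V_i)$, $\mathfrak{sl}(W_j)$. Each of these therefore corresponds to a simple ideal of $\operatorname{Lie}G^\der$. It suffices to show that these ideals are distinct.

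Suppose that two of them coincide, and let $V,V'$ be the corresponding constituents. They are both among the $V_i$ or both among the $W_j$, since $\mathfrak{sl}_3$ is not symplectic. All automorphisms of $\mathfrak{sp}_{r}$ are inner, and those of $\mathfrak{sl}_3$ are inner up to duality. After replacing $V'$ by its conjugate \eqref{dual} if necessary, $V$ and $V'$ are thus isomorphic under $G^\der$. By Schur's lemma, $V'\simeq V\otimes\chi$ for a character $\chi$ of $G$. As $V'\not\simeq V$, we have $\chi\ne1$.

In the symplectic case, $V$ and $V'$ both have determinant $\nu^{r/2}$, where $r=\dim V$. So $\chi^r=1$, which contradicts the connectedness of $G$.

In the other case, $\chi|_T$ is a quotient of two distinct weights, so $v(\chi)\ne0$ for some $v$. The slopes of $V'$ at $v$ are then a nontrivial translate of those of $V$. This contradicts \eqref{five}.
\end{proof}

\section{Weil classes}\label{s5}

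If a field $K$ acts on an abelian variety $Y$ up to isogeny, we write $H^1(Y)_\sigma$ for the eigenspace attached to $\sigma:K\to\bar\Q$.

\begin{prop}\label{weil}
Let $A$ be a unitary threefold over an algebraically closed field $L$, and $K=\End^0(A)$. There are an elliptic curve $E$ of CM type over $L$ and an embedding $K\to\End^0(E)$ such that, for both $\sigma:K\to\bar\Q$, the line
\[\textstyle\bigwedge^3H^1(A)_\sigma\otimes H^1(E)_\sigma\subset H^4(A\times E)\]
consists of algebraic classes.
\end{prop}

\begin{proof}
1) \emph{Characteristic $0$.} The span of the cycle classes is invariant under extensions of algebraically closed fields, so we may assume $L=\C$. Let $(m,3-m)$ be the signature of $K$ on the tangent space of $A$. If $m$ were $0$ or $3$, every $K$-line in $H^1(A,\Q)$ would be a sub-Hodge structure, and $A$ would not be simple. So there is an elliptic curve $E$ with an action of $K$ such that $A\times E$ has signature $(2,2)$. Then $\bigwedge^4_KH^1(A\times E,\Q)$ consists of Hodge classes, which are algebraic by Theorem \ref{markman}. Its span over $\Ql$ is the sum of our two lines.

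2) \emph{Characteristic $p>0$.} After an isogeny, the ring of integers $O_K$ acts on $A$. Let $\lambda$ be a polarisation; its Rosati involution is the complex conjugation of $K$. Put $D=A[p^\infty]$. We claim that, after a further isogeny, $D$ lifts with its $O_K$-action and $\lambda$ to a discrete valuation ring $R$ finite over the Witt ring $W(L)$.

Suppose that $p$ splits in $K$. Then $D=D_1\times D_2$, and $\lambda$ is determined by an isogeny $D_2\to D_1^\vee$. Divide $A$ by the kernel of this isogeny, and descend a multiple of $\lambda$. Now $D=D_1\times D_1^\vee$, with $O_K$ acting through its two embeddings into $\Z_p$, and $\lambda$ is an integer multiple of the tautological alternating duality. By \cite[Th.~4.4]{illusie}, $D_1$ lifts to a $p$-divisible group $\tilde D_1$ over $W(L)$. Then $\tilde D_1\times\tilde D_1^\vee$ has the required properties.

Suppose that $p$ does not split. The quadratic field $K\otimes\Q_p$ acts on each isoclinic part of the isocrystal of $D$. The algebra $K\otimes W(L)$ is either a field or a product of two fields exchanged by Frobenius. In both cases, every slope has even multiplicity. Moreover $A$ is not supersingular, since it would then be isogenous to the cube of an elliptic curve \cite[Th.~4.2]{oort2}. By symmetry and integrality, its slopes are $(0,0,\half,\half,1,1)$.

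Write $D=D^{\text{\'et}}\times D^0\times D^{\mathrm{m}}$, with $D^{\text{\'et}}$ \'etale, $D^{\mathrm m}$ multiplicative and $D^0$ of dimension $1$ and height $2$. This decomposition is functorial. The \'etale and multiplicative parts lift uniquely, together with all homomorphisms. The group $D^0$ lifts with its action of $O_K\otimes\Z_p$ to a Lubin--Tate group $\tilde D^0$ over a suitable $R$ \cite[\S2]{gross}. It remains to lift $\lambda|_{D^0}$. We have $D^0\simeq E_0[p^\infty]$ for a supersingular elliptic curve $E_0$. Since its Dieudonn\'e module has rank $2$, $\lambda|_{D^0}$ is a $\Z_p$-multiple of the principal polarisation of $E_0$. By the Serre--Tate theorem \cite[Th.~1.2.1]{katz}, $\tilde D^0$ comes from an elliptic curve lifting $E_0$, so this polarisation lifts. The claim is proven.

By Serre--Tate again, we get a polarised formal abelian scheme over $R$ with an action of $O_K$, lifting $A$. It is algebraic by Grothendieck's existence theorem. Its geometric generic fibre $\tilde A$ is a unitary threefold, since $K\subseteq\End^0(\tilde A)\subseteq\End^0(A)$. Apply 1) to $\tilde A$. After a finite extension of $R$, the resulting CM elliptic curve has good reduction $E$, and the cycles are defined over the fraction field of $R$. Specialisation of cycles is compatible with cycle classes \cite[\S20.3]{fulton}, and the specialisation isomorphism in cohomology commutes with $K$. This concludes the proof.
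\end{proof}

\section{Proof of Theorem \ref{t0}}\label{s6}

For each unitary threefold $A_j$ among the factors of $X$, let $E_j$ be the curve given by Proposition \ref{weil}. Put $Y=X\times\prod_jE_j$, and let $B$ be the product of the factors of $Y$ of CM type. We apply Sections \ref{s2}--\ref{s4} to $Y$, and write $\bar W_j$ for the conjugate of $W_j$.

Consider $H^1(Y)^{\otimes2n}$ as a K\"unneth component of $H^{2n}(Y^{2n})$. Pull-back along the diagonal $X\to Y^{2n}$ maps it onto $H^{2n}(X)$. Since $G$ is reductive, this map is onto on Tate classes. It therefore suffices to show that the Tate classes in $H^1(Y)^{\otimes2n}$ are algebraic.

Decompose $H^1(Y)$ into irreducible summands. Those of $H^1(B)$ are lines, and the others are copies of the $V_i$, $W_j$ and $\bar W_j$. Apply Theorem \ref{product} and the first fundamental theorem of invariant theory for $\Sp$ and $\SL$ \cite[Ch.~II, VI]{weyl}. We find that the $G^\der$-invariants in $H^1(Y)^{\otimes2n}$ are spanned by tensors which, up to a permutation of the $2n$ places, have the form
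\[t=u_1\otimes\dots\otimes u_l\otimes\delta_1\otimes\dots\otimes\delta_m\otimes c.\]
Here:
\begin{itemize}
\item each $u_h$ spans the $G^\der$-invariant line in a copy of $V_i\otimes V_i$ or of $W_j\otimes\bar W_j$;
\item each $\delta_h$ spans the alternating line in a copy of $W_j^{\otimes3}$ or of $\bar W_j^{\otimes3}$;
\item $c$ is a tensor product of eigenvectors of $G$ in $H^1(B)$.
\end{itemize}
All these factors are eigenvectors of $G$; we write $\chi(w)$ for the character of an eigenvector $w$. The Tate classes are thus spanned by those $t$ for which $\chi(t)=\nu^n$. Fix such a $t$.

By \eqref{dual}, $\chi(u_h)=\nu$. So $u_h$ is algebraic by Theorem \ref{faltings}.

Each $\delta_h$ is attached to some $H^1(A_j)_\sigma$. Choose $e_h\in H^1(E_j)_\sigma$ and $e'_h\in H^1(E_j)_{\bar\sigma}$ whose cup product is the class of a point. The tensor $\delta_h\otimes e_h$ is algebraic. Indeed, pull back the class of Proposition \ref{weil} by the sum map $A_j^3\to A_j$, and take its K\"unneth component in $H^1(A_j)^{\otimes3}\otimes H^1(E_j)$. Then map each $H^1(A_j)_\sigma$ to the relevant copy in $H^1(Y)$. These operations are algebraic: the K\"unneth projectors are polynomials in multiplications by integers, and the last maps are covered by Theorem \ref{faltings}.

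In particular $\chi(\delta_h)\chi(e_h)=\nu^2$. Since $\chi(e_h)\chi(e'_h)=\nu$, we get $\chi(\delta_h)=\nu\,\chi(e'_h)$. Now put
\[t'=e'_1\otimes\dots\otimes e'_m\otimes c\in H^1(B)^{\otimes 2(n-l-m)}.\]
Then $\chi(t')=\nu^{n-l-m}$. So $t'$ is a Tate class on a power of $B$, and it is algebraic by Corollary \ref{ccm}. Therefore
\[u_1\otimes\dots\otimes u_l\otimes(\delta_1\otimes e_1)\otimes\dots\otimes(\delta_m\otimes e_m)\otimes t'\]
is algebraic. For each $h$, contract $e_h$ with $e'_h$, by restricting to the diagonal of $E_j\times E_j$ and pushing forward along $E_j$. The result is $\pm t$, which proves the first assertion.

Under the hypothesis of the second assertion, $m=0$ and $B$ is isogenous to a product of elliptic curves. So $t'=c$ is a polynomial in Tate classes of degree $2$ by \cite[Th.~1]{kahn}. The same is then true of $t$ and of its pull-back to $X$.\qed

\begin{proof}[Proof of Corollary \ref{c0}]
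a) Factors of genus $0$ may be removed by the projective bundle formula. Over $\bar k$, the remaining product embeds in the product $J$ of the Jacobians, and restriction from $J$ is onto in cohomology. By semi-simplicity it is onto on Tate classes. Apply Theorem \ref{t0} to $J$.

b) Choose a model over a finitely generated subfield of $\C$. Hodge classes are Tate classes by Deligne's theorem \cite[2.9, 2.11]{deligne}. A rational class which lies in the $\Ql$-span of the cycle classes lies in their $\Q$-span.
\end{proof}

\section{Proof of Theorem \ref{t5}}\label{s7}

We keep the notation of Sections \ref{s2} and \ref{s3}. The following lemma holds in any dimension.

\begin{lemma}\label{elliptic}
Let $X=Y\times E$, where $E$ is an elliptic curve which is not of CM type and is not an isogeny factor of $Y$. Then $G^\der$ contains $1\times\SL(H^1(E))$.
\end{lemma}

\begin{proof}
Let $\mathfrak s\simeq\mathfrak{sl}_2$ be the simple ideal of $\operatorname{Lie}G^\der$ which acts on $H^1(E)$. Let $\pi,\pi'$ be the weights of $H^1(E)$. By Lemma \ref{slopes} a), $E_s$ is ordinary, so $\{v(\pi),v(\pi')\}=\{0,1\}$ for every $v$.

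Suppose that $\mathfrak s$ acts nontrivially on a constituent $V$ of $Y$. As $V$ is isotypic under $\mathfrak s$, every weight of $V$ belongs to a pair of weights $x,y$ with $x/y=\pi/\pi'$. Slopes lie in $[0,1]$, so $v(x)=v(\pi)$ for every $v$. Hence $x=\pi$ and $y=\pi'$. Then $V\simeq H^1(E)$, contrary to the hypothesis.
\end{proof}

Let now $\dim X=5$. In view of Theorem \ref{t0}, three cases remain.

1) \emph{$X$ is simple of type III.} Then $H^1(X)=V^{\oplus2}$ with $V$ orthogonal of dimension $5$, and $G^\der$ is $\SO_5$ or $S_5$. In the second case there would be five distinct slopes at some $v$, each of multiplicity $2$. This contradicts Lemma \ref{slopes} b). So $G^\der=\SO_5$. Its invariants in even tensor powers are those of $\mathbf O_5=\SO_5\times\{\pm1\}$, and are generated by the quadratic form. Hence the Tate classes are generated by divisors.

2) \emph{$X$ is simple of type IV, not of CM type.} Then $\End^0(X)=K$ is imaginary quadratic, and $H^1(X)=V_\sigma\oplus V_{\bar\sigma}$ with $\dim V_\sigma=5$.

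Suppose that $G^\der\ne\SL_5$. By \eqref{list}, the weights of $V_\sigma$ have the form $\mu$, $\mu\beta^{\pm1}$, $\mu\gamma^{\pm1}$. Since $V_\sigma\not\simeq V_{\bar\sigma}$, we have $\mu\ne\nu/\mu$. So $\lambda=v(\mu)\ne\half$ for some $v$. The multiset $\Sigma_v$ is symmetric about $\lambda$. By Lemma \ref{slopes} d), $p$ must split in $K$, so that $\Sigma_v$ is integral; moreover $\lambda$ has multiplicity $m=1$ or $3$, and $0<\lambda<1$. But both $m\lambda$ and the sum $5\lambda$ of the slopes are integers, which is absurd.

Thus $G^\der=\SL_5$. It can have invariants in $\bigwedge^aV_\sigma\otimes\bigwedge^bV_{\bar\sigma}$ only if $a\equiv b\pmod 5$. If $a+b$ is even, this forces $a=b$. The invariants are then those of $\GL_5$, which are generated by divisors.

3) \emph{$X=Y\times E$, with $Y$ a simple fourfold satisfying neither (b) nor (c).} By the K\"unneth formula, it suffices to show that $G^\der$ has no invariants in $H^{i}(Y)\otimes H^1(E)$ for $i$ odd. If $E$ is not of CM type, this follows from Lemma \ref{elliptic}. Otherwise $G^\der$ acts trivially on $H^1(E)$, and it is enough to find in $G^\der$ an element acting by $-1$ on $H^1(Y)$.

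If $r(Y)=2$, the simply connected cover of $G^\der$ is a product of copies of $\SL_2$, and each constituent is the standard representation of one of them. We take $(-1,\dots,-1)$. Otherwise $r(Y)$ is $4$ or $8$, and under $G^\der$ every constituent of $Y$ is isomorphic to a fixed one $V$ or to its dual. If $r(Y)=4$, all the groups in \eqref{list} contain $-1$. If $r(Y)=8$, then $V$ is symplectic, so the sum of the positive coroots, evaluated at $-1$, acts on it by $-1$.\qed

\end{document}
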